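\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newcommand{\R}{\mathbb R}
\newcommand{\e}{\varepsilon}
\newcommand{\CD}{\mathsf{CD}}
\newcommand{\RCD}{\mathsf{RCD}}
\DeclareMathOperator{\Ch}{Ch}
\DeclareMathOperator{\TV}{TV}
\DeclareMathOperator{\lip}{lip}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\sd}{sd}
\DeclareMathOperator*{\esssup}{ess\,sup}

\title[Mean curvature flow under synthetic Ricci bounds]{Regular sets in metric measure spaces with Ricci curvature bounded below and the level set mean curvature flow}
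\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
In a metric measure space satisfying the curvature-dimension condition $\CD(K,N)$, we approximate any bounded set by a set whose inner and outer distance functions satisfy explicit Laplacian bounds. The space may be collapsed, branching and non-Riemannian.

From this approximation we deduce that the level set mean curvature flow exists and is unique in every such space, that it is the limit of the minimizing movements of the perimeter, and that it is stable under measured Gromov--Hausdorff convergence. In particular, the classical level set flows converge along any convergent sequence of Riemannian manifolds of fixed dimension with a common lower Ricci bound.
\end{abstract}

\maketitle

\section{Introduction}

This paper asks whether sets can be moved by their mean curvature in a space that has a lower bound on the Ricci curvature but no smooth structure.

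Here is a concrete form of the question. Let $M_n$ be closed Riemannian manifolds of the same dimension, with $\mathrm{Ric}\geq K$ and bounded diameters. A subsequence converges to a metric measure space, which may have a lower dimension and a dense singular set. The heat flows of $M_n$ are known to converge to a flow that is intrinsic to the limit. Is the same true for the mean curvature flows? As far as we know, this has been open, and no well-posed mean curvature flow has been available on Ricci limit spaces or on Alexandrov spaces. We give an affirmative answer in the whole class of spaces of Lott, Sturm and Villani \cite{LV,St}.

Throughout, $K\in\R$, $1<N<\infty$, and $(X,d,m)$ is a $\CD(K,N)$ space in the sense of \cite{St}. It is complete and separable, it has more than one point, $m$ is finite on bounded sets, and $\supp m=X$. We assume neither that the heat flow is linear nor that geodesics are non-branching. We write $\lip f(x):=\limsup_{y\to x}|f(y)-f(x)|/d(x,y)$ for the slope, and $\Lip_c(U)$ for the Lipschitz functions with compact support in $U$. The total variation and the perimeter are
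\[
 \TV(u):=\inf\Big\{\liminf_{i\to\infty}\int\lip g_i\,dm:\ g_i\in \Lip_{\rm loc}(X),\ g_i\to u\text{ in }L^1_{\rm loc}\Big\},
\]
and $P(A):=\TV(1_A)$.

The basic obstacle is the absence of smooth sets on which the curvature could be evaluated. Giga and Po\v z\'ar \cite{GP} met a similar obstacle in the crystalline flow, where smooth sets exist but need not have a curvature. They approximate an arbitrary set by running the total variation flow from its signed distance function for a short time. The variational structure supplies a Cahn--Hoffman vector field, and Wulff shapes control the displacement. We adopt this idea, with one implicit time step in place of the flow and with balls in place of Wulff shapes. The vector field is replaced by a bound of the following kind on the distance function.

\begin{definition}\label{de:lap}
Let $U\subset X$ be open, $f$ locally Lipschitz and $G$ continuous on $X$. We say that $\Delta f\leq G$ in $U$ if
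\begin{equation}\label{lap}
 \frac12\int\big(\lip^2(f+\rho)-\lip^2 f\big)\,dm\geq-\int G\rho\,dm
 \qquad\text{for all }0\leq\rho\in\Lip_c(U).
\end{equation}
We say that $\Delta f\geq G$ if $\Delta(-f)\leq-G$.
\end{definition}

For a Borel set $A$, let $A^+$ and $A^-$ be the supports of the restrictions of $m$ to $A$ and to $X\setminus A$. These closed sets cover $X$. Put $d_A^\pm:=\dist(\cdot,A^\pm)$, where $\dist(\cdot,\emptyset)=\infty$. If both sets are nonempty, the signed distance $\sd_A:=d_A^+-d_A^-$ is $1$-Lipschitz, because $X$ is geodesic. Our approximation result reads as follows.

\begin{theorem}\label{th:main}
There is $C=C(K,N)>0$ with the following property. Let $A$ be a bounded Borel set with $A^\pm\neq\emptyset$, and let $0<h<1/C$. Then
\begin{equation}\label{atw}
 B\mapsto P(B)+\frac1h\int_B\sd_A\,dm
\end{equation}
has a minimizer among Borel sets. Every minimizer $B$ satisfies
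\begin{equation}\label{displacement}
 \min(d_B^\pm,1)^2\geq\min(d_A^\pm,1)^2-Ch\qquad\text{on }X,
\end{equation}
and, if $B^\pm\ne\emptyset$,
\begin{equation}\label{regular}
 \Delta d_B^\pm\leq\frac{d_B^\pm\mp\sd_A}{h}-Kd_B^\pm\qquad\text{in }X\setminus B^\pm .
\end{equation}
\end{theorem}

By \eqref{displacement}, $B^\pm$ lies within distance $\sqrt{Ch}$ of $A^\pm$. In particular, $B$ is bounded after removing a null set, and the step can be repeated. A \emph{discrete flow} with time step $h$ is a sequence of bounded sets $A_0,A_1,\dots$ in which $A_{j}$ minimizes \eqref{atw} with $A=A_{j-1}$. If one of $A_{j-1}^\pm$ is empty, we put $A_j=A_{j-1}$.

Inequality \eqref{regular} is a time discretization of
\begin{equation}\label{formal}
 \partial_td_E\geq\Delta d_E+Kd_E\quad\text{in }\{d_E>0\},\qquad d_E(x,t):=\dist(x,E_t),
\end{equation}
where $E_t$ is the time slice of a closed set $E\subset X\times[0,\infty)$. Sets that satisfy \eqref{formal} and do not jump outward will be called \emph{superflows}; see Definition~\ref{de:flow}. A superflow is \emph{bounded} if its part in $X\times[0,T]$ is compact for each $T$. A \emph{level set solution} is a continuous function on $X\times[0,\infty)$, with compact support in each $X\times[0,T]$, such that $\{u\leq\lambda\}$ and $\{u\geq\lambda\}$ are superflows for all $\lambda\in\R$.

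\begin{theorem}[Comparison principle]\label{th:comparison}
If $E$ and $F$ are superflows and one of them is bounded, then
\[
 \dist(E_t,F_t)\geq e^{Kt}\dist(E_0,F_0),\qquad t\geq0.
\]
Two level set solutions that are ordered at $t=0$ are ordered at all times.
\end{theorem}

We write $X_n\to X_\infty$ \emph{in} $Y$ if $(X_n,d,m_n)$, $n\leq\infty$, are $\CD(K,N)$ spaces given as closed subsets of a proper metric space $(Y,d)$, the sets $X_n$ converge to $X_\infty$ in the Kuratowski sense, and $m_n\to m_\infty$ in duality with $C_c(Y)$. Every pointed measured Gromov--Hausdorff convergent sequence of $\CD(K,N)$ spaces can be realized in this way \cite{GMS}.

\begin{theorem}[Stability]\label{th:stability}
Let $X_n\to X_\infty$ in $Y$ and $u^0\in C_c(Y)$. Let $u_n$ be level set solutions on $X_n$, $n\leq\infty$, with $u_\infty(\cdot,0)=u^0$ on $X_\infty$ and $\sup_{X_n}|u_n(\cdot,0)-u^0|\to0$. Then
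\[
 u_n(x_n,t_n)\to u_\infty(x,t)\qquad\text{whenever }X_n\ni x_n\to x,\ t_n\to t .
\]
\end{theorem}

\begin{theorem}[Well-posedness]\label{th:wellposed}
For every $u^0\in C_c(X)$ there is exactly one level set solution $u$ with $u(\cdot,0)=u^0$. It does not depend on the choice of admissible $K$ and $N$, and
\[
 \Lip u(\cdot,t)\leq e^{-Kt}\Lip u^0 .
\]
If $\{u^0\leq\lambda\}$ is compact, then $\{u\leq\lambda\}$ is the largest bounded superflow starting from this set, and hence is determined by it.
\end{theorem}

The last theorem identifies this evolution as the mean curvature flow.

\begin{theorem}\label{th:consistency}
Let $u$ be the level set solution with initial data $u^0$.
\begin{enumerate}
\item[(a)] Let $A_0$ be a bounded Borel set with $\{u^0<\lambda\}\subset A_0\subset\{u^0\leq\lambda\}$, and let $(A^n_j)_j$ be discrete flows from $A_0$ with time steps $h_n\to0$. Let $(x_n,j_nh_n)\to(x,t)$. If $x_n\in(A^n_{j_n})^+$ for all $n$, then $u(x,t)\leq\lambda$. If $x_n\in(A^n_{j_n})^-$ for all $n$, then $u(x,t)\geq\lambda$.
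\item[(b)] The function $t\mapsto\TV(u(\cdot,t))$ is nonincreasing.
\item[(c)] If $X$ is a complete Riemannian manifold of dimension at least two with its volume measure, and $\{u^0\leq\lambda\}$ is compact, then $\{u\leq\lambda\}$ is the classical level set flow of this set.
\end{enumerate}
\end{theorem}

Theorems~\ref{th:stability} and \ref{th:consistency}(c) answer the question about the manifolds $M_n$, with or without collapse. Note that multiplying $m$ by a constant does not change the flow. We make no claim about the regularity of the level sets, which can fatten already in $\R^2$.

\subsection{Relationship to the total variation energy and the crystalline flow}
Functional \eqref{atw} is that of Almgren, Taylor and Wang \cite{ATW} and of Luckhaus and Sturzenhecker \cite{LS}. Chambolle \cite{Cha} observed that it is minimized by the zero sublevel set of the function obtained from $\sd_A$ by one implicit Euler step of the total variation flow. In this sense Theorem~\ref{th:main} is a counterpart of \cite[Theorem 1.3]{GP}.

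The link is closer than an analogy. The space $\R^n$ with any norm and the Lebesgue measure satisfies $\CD(0,n)$ \cite{Vi}, and $P$ is the anisotropic perimeter of the dual norm $\sigma$. For a polyhedral norm, \eqref{atw} is the scheme for the crystalline flow with mobility $\sigma$. Our setting thus includes the nonlocal behavior of facets. For this reason we never evaluate a Laplacian at a point. All comparisons take place on a neighborhood of a whole contact set.

\subsection{Literature overview}
The level set flow was constructed in $\R^n$ by Chen, Giga and Goto \cite{CGG} and by Evans and Spruck \cite{ES}, and on Riemannian manifolds by Ilmanen \cite{Il}. For the avoidance principle on manifolds see \cite{HW}. Smooth space-dependent anisotropies on $\R^n$ are treated in \cite{CDM}. The usual stability theorem for viscosity solutions requires convergence of the coefficients of the equation in charts, which a lower Ricci bound does not provide.

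The crystalline flow in arbitrary dimension was constructed in \cite{CMP,CMNP,GP}. Formulation \eqref{formal} goes back to Soner \cite{So}. From Chambolle, Morini and Ponsiglione \cite{CMP} we take the plan of deriving it from the minimizing movements and of proving comparison in the region between the two sets. Recent work in this direction, such as \cite{ACM,ADMS}, is set in Euclidean space. The derivation of \eqref{regular} in \cite{CMP} depends on translations, as does the comparison principle in \cite{GP}.

On metric measure spaces, the total variation flow is available \cite{GM}, and the heat flow is stable under lower Ricci bounds \cite{GMS}. These are gradient flows of convex functionals in $L^2$, which the mean curvature flow is not. The closest results to Theorem~\ref{th:main} are the Laplacian bounds for the distance from minimal and isoperimetric boundaries in $\RCD$ spaces, due to Mondino and Semola \cite{MS}, Antonelli, Pasqualetto, Pozzetta and Semola \cite{APPS}, and Gigli, Mondino and Semola \cite{GMSe}. In Section~\ref{sec:construction} we follow their strategy, which has roots in \cite{CC}, of moving a test function to the boundary by a Hopf--Lax transform. They control the Laplacian of the transform by the Wasserstein contraction of the linear heat flow. This contraction fails in non-Euclidean Minkowski spaces \cite{OS}.

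We use instead an $L^2$ projection onto pairs of admissible Kantorovich potentials. It is the dual form of an unbalanced transport problem, cf.\ \cite{LMS}. The resulting energy inequality is related to the five gradients inequality of \cite{DMSV}. Its proof uses the method of differentiating the entropy along geodesics from \cite{AGS,Gi}.

\subsection*{Outline}
Section~\ref{sec:pair} collects the calculus that we need and proves a two-point principle, which replaces translations. Theorem~\ref{th:main} is proved in Section~\ref{sec:construction}. The results on the flow are proved in Section~\ref{sec:flow}.

\section{Comparison of a pair of functions}\label{sec:pair}

\subsection{Review of known facts}
Geodesics are minimizing and have constant speed on $[0,1]$. Integrals are taken with respect to $m$ unless another measure is shown. We use the following results.

\smallskip
(F1) $X$ is proper and geodesic, $m$ is locally doubling, and a local $(1,1)$-Poincar\'e inequality holds \cite{St,Ra}. Hence the Lebesgue differentiation theorem holds. Sequences of sets with bounded perimeters are precompact in $L^1_{\rm loc}$, $\TV$ is lower semicontinuous in $L^1_{\rm loc}$, and $\TV(u)=\int_\R P(\{u<\lambda\})\,d\lambda$ \cite{Mi}.

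(F2) Let $\rho_0,\rho_1\geq0$ be bounded and compactly supported, with the same positive integral. There is a finite measure $\Pi$ on geodesics such that the law $\pi$ of $(\gamma_0,\gamma_1)$ is an optimal coupling of $\rho_0m$ and $\rho_1m$ for the cost $d^2$, the law of $\gamma_s$ has a density $\rho_s$, and $e(s):=\int\rho_s\log\rho_s$ satisfies
\[
 e(s)\leq(1-s)e(0)+se(1)-\frac K2s(1-s)\int d^2\,d\pi .
\]
This is the limit of infinite dimension parameter in the definition of \cite{St}, lifted to geodesics by \cite[Corollary 7.22]{Vi}.

(F3) There is $C_0=C_0(K,N)>0$ such that $m(S)\leq(1+C_0t)\,m(S_t)$ for compact $S\subset B_2(x_0)$ and $0<t\leq\frac12$. Here $S_t$ consists of the points $\gamma_t$ of all geodesics from $S$ to $x_0$. This follows from the Brunn--Minkowski inequality \cite{St} by shrinking one of the sets to $x_0$.

(F4) The Cheeger energy $\Ch$ is the $L^2$-relaxation of $\frac12\int\lip^2f$ from $\Lip_c(X)$. It is convex, even and lower semicontinuous. If $\Ch(f)<\infty$, $|f|\leq R$ and $f$ has compact support, then $f$ is the limit, in $L^2$ and in energy, of Lipschitz functions bounded by $R$ with a common compact support. For $f\in\Lip_c(X)$ we have $\Ch(f)=\frac12\int\lip^2f$. For locally Lipschitz $f,g$ we have $\lip f=\lip g$ a.e.\ on $\{f=g\}$, and $\lip f$ agrees a.e.\ with $\lip^+f(x):=\limsup_{y\to x}(f(y)-f(x))_+/d(x,y)$. See \cite{Che,AGS,AGS2}.

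(F5) Let $X_n\to X_\infty$ in $Y$ and $w\in\Lip_c(Y)$. If $\|w_n-w\|_{L^2(m_n)}\to0$, then $\Ch_\infty(w)\leq\liminf\Ch_n(w_n)$. There is such a sequence with $w_n\in\Lip_c(X_n)$ and $\Ch_n(w_n)\to\Ch_\infty(w)$. This is a special case of the Mosco convergence in \cite[Theorem 6.8]{GMS}.

\subsection{Laplacian bounds}
For each $x$, the map $f\mapsto\lip f(x)$ is a seminorm. Therefore
\[
 \Gamma(f;\rho):=\lim_{\e\searrow0}\frac{\lip^2(f+\e\rho)-\lip^2f}{2\e}
\]
exists as a monotone limit, $|\Gamma(f;\rho)|\leq\lip f\,\lip\rho$, and
\begin{equation}\label{gamma}
 \Gamma(\alpha f;\beta\rho+\beta' f)=\alpha\beta\,\Gamma(f;\rho)+\alpha\beta'\lip^2f,\qquad\alpha>0,\ \beta\geq0,\ \beta'\in\R.
\end{equation}
The value at $x$ is unchanged if a function with zero slope at $x$ is added to $f$ or to $\rho$. By convexity, $\Delta f\leq G$ in $U$ is equivalent to $\int\Gamma(f;\rho)\geq-\int G\rho$ for all $0\leq\rho\in\Lip_c(U)$. For the same reason it suffices to check \eqref{lap} for a small multiple of each $\rho$.

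\begin{lemma}\label{le:calculus}
Let $U$ be open and $a,b\in\R$.
\begin{enumerate}
\item[(a)] Let $\Delta f\leq a$ and $\Delta g\leq b$ in $U$. If the set of minimum points of $f+g$ in $U$ is nonempty and compact, then $a+b\geq0$.
\item[(b)] Let $f=\min(f_1,\dots,f_k)$. If $\Delta f_j\leq a$ in an open set $U_j\supset U\cap\{f_j=f\}$ for each $j$, then $\Delta f\leq a$ in $U$.
\item[(c)] Let $\Delta f\leq a$ in $U$ and $\Psi\in C^2$. If $\Psi'(f)>0$ and $\Psi''(f)\lip^2f\leq b$ in $U$, then $\Delta\Psi(f)\leq a\Psi'(f)+b$ in $U$.
\item[(d)] For $r=d(\cdot,x_0)$ we have $\Delta(r^2/2)\leq C_0$ in $B_2(x_0)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Let $\mu$ be the minimum and $V\Subset U$ a neighborhood of the minimum points. For small $\e>0$, the function $\rho=(\mu+\e-f-g)_+1_V$ is in $\Lip_c(U)$ and is not zero. On $\{\rho>0\}$ we have $\lip(f+\rho)=\lip g$ and $\lip(g+\rho)=\lip f$. Adding \eqref{lap} for $f$ and for $g$ gives $0\geq-(a+b)\int\rho$.

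(b) Let $0\leq\rho\in\Lip_c(U)$. After passing to a small multiple, the compact set $\supp\rho\cap\{f_j\leq f+\rho\}$ lies in $U_j$ for each $j$. Put $w_j=\min(f+\rho,f_1,\dots,f_j)$, so that $w_0=f+\rho$ and $w_k=f$. Then $\rho_j:=w_{j-1}-w_j\in\Lip_c(U_j)$. On $\{\rho_j>0\}$ we have $w_j=f_j$ and $w_{j-1}=f_j+\rho_j$. Hence $\frac12\int(\lip^2w_{j-1}-\lip^2w_j)\geq-a\int\rho_j$, and we sum over $j$.

(c) By \eqref{gamma}, $\Gamma(\Psi(f);\rho)=\Gamma(f;\Psi'(f)\rho)-\Psi''(f)\rho\lip^2f$ in $U$. We integrate this identity.

(d) Let $q=r^2/2$, so that $\lip q=r$, and let $0\leq\rho\in\Lip_c(B_2(x_0))$. Let $\rho^t(x)$ be the minimum of $\rho(\gamma_t)$ over geodesics from $x$ to $x_0$. It is lower semicontinuous in $x$. Applying (F3) to compact subsets of $\{\rho^t>s\}\cap B_2(x_0)$ and integrating in $s>0$, we get $\int_{B_2(x_0)}\rho^t\leq(1+C_0t)\int\rho$. We have $d(x,\gamma_t)=tr(x)$ and $q(x)-q(\gamma_t)=(t-t^2/2)r(x)^2$. Hence for every $\e>0$
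\[
 \limsup_{t\searrow0}\frac{\rho-\rho^t}t\leq\frac{r\lip(q+\e\rho)-r^2}\e\leq\frac{\lip^2(q+\e\rho)-r^2}{2\e}.
\]
The quotients on the left are uniformly bounded on $B_2(x_0)$. Fatou's lemma gives $\int\Gamma(q;\rho)\geq-C_0\int\rho$.
\end{proof}

\subsection{A two-point principle}
Fix $\tau,k>0$ and let $c(x,y)=d(x,y)^2/(2\tau)+k$. A pair $(a,b)\in L^2\times L^2$ is \emph{admissible} if $a(x)-b(y)\leq c(x,y)$ for $m\otimes m$-a.e.\ $(x,y)$. The inequality then holds for all Lebesgue points $x$ of $a$ and $y$ of $b$. Thus it holds a.e.\ with respect to any measure with absolutely continuous marginals. Admissible pairs form a nonempty closed convex set.

\begin{proposition}\label{pr:projection}
Let $u,v$ be bounded and compactly supported, with finite Cheeger energy. Let $(a,b)$ be the admissible pair closest to $(u,v)$ in $L^2\times L^2$. Then $\rho_0:=u-a$ and $\rho_1:=b-v$ are nonnegative, bounded and compactly supported, and have the same integral. Every $d^2$-optimal coupling $\pi$ of $\rho_0m$ and $\rho_1m$ is concentrated on $\{a(x)-b(y)=c(x,y)\}$, and
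\begin{equation}\label{energy}
 \Ch(a)+\Ch(b)\leq\Ch(u)+\Ch(v)-\frac K\tau\int d^2\,d\pi .
\end{equation}
\end{proposition}

\begin{proof}
\emph{Step 1: the coupling.} Let $|u|,|v|\leq R$, and let $Z$ be the closed $2\sqrt{R\tau}$-neighborhood of $\supp u\cup\supp v$. Outside $Z\times Z$ we have $u(x)-v(y)\leq c(x,y)$. Let $(a',b')$ be any pair on $Z$ that satisfies the constraint on $Z\times Z$. Replace it by
\[
 \big(\max(\min(a',u),-R),\ \min(\max(b',v),R)\big),
\]
and extend the result by $(u,v)$ outside $Z$. The new pair is admissible, since $c\geq0$, and pointwise it is at least as close to $(u,v)$. By uniqueness of the projection, $-R\leq a\leq u$, $v\leq b\leq R$, and $\rho_0,\rho_1$ vanish outside $Z$. Moreover, $(a,b)$ is also the closest pair for the problem posed on $Z$. Its first variation gives
\[
 \int(\rho_0a'-\rho_1b')\leq\int(\rho_0a-\rho_1b)
\]
for all bounded $(a',b')$ as above. The choice $(a\pm1,b\pm1)$ shows that $\int\rho_0=\int\rho_1$. For an optimal $\pi$, Kantorovich duality now gives $\int c\,d\pi\leq\int(a(x)-b(y))\,d\pi$. Hence $a(x)-b(y)=c$ holds $\pi$-a.e., and
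\begin{equation}\label{cost}
 \frac1{2\tau}\int d^2\,d\pi=\int(\rho_0a-\rho_1b-k\rho_0).
\end{equation}

\emph{Step 2: Lipschitz data.} Suppose that $u,v$ are Lipschitz. We may assume that $\int\rho_0>0$. Let $\tilde c=\min(c,2R)$, which is Lipschitz, and put
\[
 \tilde a(x)=\min\Big(u(x),\inf_y\big(b(y)+\tilde c(x,y)\big)\Big),\qquad
 \tilde b(y)=\max\Big(v(y),\sup_x\big(\tilde a(x)-\tilde c(x,y)\big)\Big),
\]
with the infimum taken over Lebesgue points of $b$. This is an admissible Lipschitz pair with $a\leq\tilde a\leq u$ and $v\leq\tilde b\leq b$ a.e. It therefore coincides with $(a,b)$. So $a,b,\rho_0,\rho_1$ are Lipschitz, and the constraint holds everywhere.

Take $\Pi$ from (F2). Its geodesics lie in a compact set $Z'$. Fix $\theta>0$. We use the inequality $z\log z\geq z\log z'+z-z'$ on $Z'$, with $z=\rho_s$ and $z'=\rho_0+\theta s$. Together with $e(0)\leq\int\rho_0\log(\rho_0+\theta s)$, it gives
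\begin{equation}\label{entropy}
 \frac{e(s)-e(0)}s\geq\int\frac1s\log\frac{\rho_0(\gamma_s)+\theta s}{\rho_0(\gamma_0)+\theta s}\,d\Pi-\theta\,m(Z').
\end{equation}
There is $L$ with $|\rho_0(\gamma_s)-\rho_0(\gamma_0)|\leq Ls$. The modulus of the integrand is thus at most $L(1+L/\theta)/\rho_0(\gamma_0)$. This bound is integrable, since $\int\rho_0(\gamma_0)^{-1}d\Pi=m(\{\rho_0>0\})$.

For $\Pi$-a.e.\ $\gamma$ we have $a\leq b(\gamma_1)+c(\cdot,\gamma_1)$ with equality at $\gamma_0$. With $\ell=d(\gamma_0,\gamma_1)$, this implies
\[
 \lip^+a(\gamma_0)\leq\ell/\tau,\qquad a(\gamma_s)-a(\gamma_0)\leq-(s-s^2/2)\,\ell^2/\tau .
\]
Since $\rho_0=u-a$, Young's inequality and (F4) give, for $\Pi$-a.e.\ $\gamma$,
\[
 \liminf_{s\searrow0}\frac{\rho_0(\gamma_s)-\rho_0(\gamma_0)}s\geq\frac{\ell^2}\tau-\ell\lip u(\gamma_0)\geq\frac\tau2\big(\lip^2a-\lip^2u\big)(\gamma_0).
\]
We apply Fatou's lemma in \eqref{entropy} and then let $\theta\to0$. The result is
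\[
 \liminf_{s\searrow0}\frac{e(s)-e(0)}s\geq\frac\tau2\int_{\{\rho_0>0\}}(\lip^2a-\lip^2u)=\tau\big(\Ch(a)-\Ch(u)\big).
\]
The same argument for the reversed geodesics and the pair $(-b,-a)$ gives
\[
 \liminf_{s\searrow0}\frac{e(1-s)-e(1)}s\geq\tau\big(\Ch(b)-\Ch(v)\big).
\]
By (F2), the sum of the two difference quotients is at most $-K(1-s)\int d^2d\pi$. This proves \eqref{energy}.

\emph{Step 3: general data.} Approximate $u,v$ as in (F4). The projections converge in $L^2$, and one set $Z$ serves for the whole sequence. The transport costs converge by \eqref{cost}. Lower semicontinuity of $\Ch$ gives \eqref{energy}.
\end{proof}

\begin{corollary}\label{co:twopoint}
Let $u,v$ be as above, and suppose that
\[
 \kappa:=\esssup_{x,y}\big(u(x)-v(y)-d(x,y)\big)>0.
\]
For every $\e>0$ there is a nonzero finite measure $\pi$, concentrated on the set where $u(x)-v(y)-d(x,y)>\kappa-\e$, whose marginals have densities $\rho_0,\rho_1\leq\e$, and such that
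\[
 \Ch(u-\rho_0)+\Ch(v+\rho_1)\leq\Ch(u)+\Ch(v)-\int(Kd-\e)\,d\pi .
\]
\end{corollary}

\begin{proof}
Let $|u|,|v|\leq R$ and $0<\eta<\min(\e,\kappa)$. Consider the costs
\[
 c=\frac{d^2}{2\tau}+\frac\tau2+\kappa-\eta=d+\frac{(d-\tau)^2}{2\tau}+\kappa-\eta .
\]
The set where $u(x)-v(y)-d>\kappa-\eta$ has positive measure, and $d\leq2R$ on it. Hence $(u,v)$ is not admissible for some rational $\tau\in(0,2R]$. For this $\tau$, Proposition~\ref{pr:projection} gives $\pi\neq0$. The pairs $(\max(a,u-\eta),b)$ and $(a,\min(b,v+\eta))$ are admissible, so $\rho_0,\rho_1\leq\eta$ by minimality. Moreover, $\pi$-a.e.,
\[
 d+\kappa\geq u(x)-v(y)\geq a(x)-b(y)=c .
\]
Thus $\pi$ is concentrated as claimed, and $(d-\tau)^2\leq2\tau\eta$ holds $\pi$-a.e. Consequently
\[
 |d^2/\tau-d|\leq|d-\tau|+(d-\tau)^2/\tau\leq2\sqrt{R\eta}+2\eta .
\]
For small $\eta$, the assertion follows from \eqref{energy}.
\end{proof}

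\section{Construction of a regular set}\label{sec:construction}

Let $f\in C(X)$. We study sets $B$ of finite perimeter such that
\begin{equation}\label{inward}
 P(B)+\int_{B\cap V}f\leq P(B\setminus V)\qquad\text{for all bounded open }V.
\end{equation}
Formally, the mean curvature of $\partial B$ is at most $-f$. The first lemma shows that a function with unit slope and a lower Laplacian bound is a barrier for such a set.

\begin{lemma}\label{le:barrier}
Let $B$ satisfy \eqref{inward}, and let $s_0<s_1$. Let $\psi$ be $1$-Lipschitz on $X$ with $\{\psi\geq s_0\}$ compact, and let $U$ be an open set containing $B^+\cap\{\psi\geq s_0\}$. Suppose that
\[
 \Delta\psi\geq H\text{ in }U,\quad\lip\psi=1\text{ on }U\cap\{s_0<\psi<s_1\},\quad H+f>0\text{ on }U\cap\{\psi>s_0\}.
\]
Then $\psi\leq s_0$ on $B^+$.
\end{lemma}

\begin{proof}
Put $L=s_1-s_0$, $\xi=\min((\psi-s_0)_+,L)$ and $S=\{s_0<\psi<s_1\}$. Take locally Lipschitz functions $0\leq g_i\leq1$ with $g_i\to1_B$ in $L^1_{\rm loc}$ and $\int\lip g_i\to P(B)$. The compact set $\{\psi\geq s_0\}\setminus U$ is disjoint from $B^+$. Choose $\chi\in\Lip_c(X\setminus B^+)$ with $0\leq\chi\leq1$ and $\chi=1$ near this set. Since $\int g_i\lip\chi\to0$, we may replace $g_i$ by $(1-\chi)g_i$. Then $g_i\xi\in\Lip_c(U)$.

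Fix $g=g_i$. We have $\lip\psi=0$ a.e.\ on $\{\psi=s_0\}\cup\{\psi=s_1\}$. Away from these two level sets we use \eqref{gamma}, and obtain
\begin{equation}\label{green}
 \int Hg\xi\leq\int\Gamma(-\psi;g\xi)\leq\int\xi\lip g-\int_Sg .
\end{equation}
Next, $\chi_{s,\delta}=\min(1,(s+\delta-\xi)_+/\delta)$ converges to $1_{\{\xi\leq s\}}$ as $\delta\to0$, and
\[
 \lip(g\chi_{s,\delta})\leq\chi_{s,\delta}\lip g+\delta^{-1}1_{\{s\leq\xi\leq s+\delta\}}\,g\lip\xi .
\]
Since $\lip\xi\leq1_S$ a.e., Fatou's lemma, Fubini's theorem and \eqref{green} give
\[
 \int_0^L\TV(g1_{\{\xi\leq s\}})\,ds\leq\int(L-\xi)\lip g+\int_Sg\leq L\int\lip g-\int Hg\xi .
\]
We let $i\to\infty$ and use \eqref{inward} with $V=\{\xi>s\}$:
\[
 LP(B)+\int_Bf\xi\leq\int_0^LP(B\setminus\{\xi>s\})\,ds\leq LP(B)-\int_BH\xi .
\]
Thus $\int_B(H+f)\xi\leq0$. The open set $\{\psi>s_0\}$ therefore meets $B$ in a null set, and so it does not meet $B^+$.
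\end{proof}

\begin{proposition}\label{pr:distance}
Let $B$ satisfy \eqref{inward}, with $B^+\neq\emptyset$, and let $g=d_B^+$. Let $G\in C(X)$ satisfy
\begin{equation}\label{foot}
 G(x)+Kd(x,y)+f(y)\geq0\qquad\text{if }x\notin B^+,\ y\in B^+,\ d(x,y)=g(x).
\end{equation}
Then $\Delta g\leq G$ in $X\setminus B^+$.
\end{proposition}

\begin{proof}
We suppose that \eqref{lap} fails for some $0\leq\rho\in\Lip_c(X\setminus B^+)$, and construct a barrier that contradicts Lemma~\ref{le:barrier}.

\emph{Step 1: the test function.} Let $S=\supp\rho$. Take $\chi\in\Lip_c(X)$ with $0\leq\chi\leq1$ and $\chi=1$ near $S$. For a small $\eta>0$, the functional
\[
 J(\zeta)=\Ch(\chi g+\zeta)+\int(G+3\eta)\zeta
\]
satisfies $J(\rho)<J(0)$. It is convex and lower semicontinuous, so it has a minimizer $\zeta$ in $\{\zeta\in L^2:0\leq\zeta\leq\rho\}$. We have $\delta:=\esssup\zeta>0$. We choose a representative with $0\leq\zeta\leq\min(\rho,\delta)$ everywhere, and put
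\[
 u=\chi g+\zeta,\qquad\psi(y)=\esssup_x\big(u(x)-d(x,y)\big).
\]
The function $\psi$ is $1$-Lipschitz and has compact superlevel sets. If $x$ is a Lebesgue point of $u$, then $\psi\geq u(x)-d(x,\cdot)$ on $X$.

By \eqref{foot} and compactness, there is $0<\beta<\min(\delta/4,\dist(S,B^+))$ such that $G(x)+Kd(x,y)+f(y)>-\eta$ whenever $x\in S$, $g(y)\leq\beta$ and $d(x,y)\leq g(x)+2\beta$. Let
\[
 U=\{g<\beta\}\cap\{\psi>\delta-\beta\}.
\]
Suppose that $y\in U$ and $u(x)-d(x,y)>\psi(y)-\beta$. Then $\zeta(x)+g(x)-d(x,y)>\delta-2\beta$. Since $g(x)-d(x,y)\leq g(y)<\beta$ and $\zeta\leq\delta$, we get $\zeta(x)>\delta-3\beta$ and $d(x,y)<g(x)+2\beta$. Therefore such a pair satisfies
\begin{equation}\label{near}
 \zeta(x)>\beta,\qquad x\in S,\qquad G(x)+Kd(x,y)+f(y)>-\eta .
\end{equation}

\emph{Step 2: $\lip\psi=1$ in $U$.} Let $y\in U$, and take Lebesgue points $x_i$ with $u(x_i)-d(x_i,y)\to\psi(y)$. By \eqref{near}, a subsequence converges to some $\bar x\in S$, and $\bar x\neq y$ because $g(y)<\beta$. Then $\psi(z)\geq\psi(y)+d(\bar x,y)-d(\bar x,z)$ for all $z$. So $\psi$ grows at unit rate along a geodesic from $y$ to $\bar x$.

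\emph{Step 3: $\Delta\psi\geq\eta-f$ in $U$.} Let $0\leq\varrho\in\Lip_c(U)$, and let $\xi$ minimize
\[
 J_1(\xi)=\Ch(\psi_+-\xi)+\int(f-\eta)\xi
\]
in $\{\xi\in L^2:0\leq\xi\leq\varrho\}$. Since $\psi>0$ in $U$, the required inequality is $J_1(\varrho)\geq J_1(0)$. It suffices to show that $\xi=0$.

Otherwise put $v=\psi_+-\xi$. Then
\[
 \kappa=\esssup_{x,y}\big(u(x)-v(y)-d(x,y)\big)=\esssup(\psi-v)=\esssup\xi>0 .
\]
Apply Corollary~\ref{co:twopoint} with $\e<\min(\kappa/2,\beta,\eta)$. For $\pi$-a.e.\ $(x,y)$,
\[
 \psi(y)\geq u(x)-d(x,y)>\psi_+(y)-\xi(y)+\kappa-\e\geq\psi(y)-\e .
\]
It follows that $\xi(y)>\kappa-\e>\e$. Hence $y\in U$, and \eqref{near} holds. As $\rho_0,\rho_1\leq\e$, we conclude that $\rho_0\leq\zeta$ and $\rho_1\leq\xi$ a.e. So $\zeta-\rho_0$ and $\xi-\rho_1$ are competitors in the two minimization problems, and
\begin{align*}
 0&\leq J(\zeta-\rho_0)-J(\zeta)+J_1(\xi-\rho_1)-J_1(\xi)\\
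 &\leq-\int\big(G(x)+Kd(x,y)+f(y)+2\eta-\e\big)\,d\pi<0 .
\end{align*}
This contradiction shows that $\xi=0$.

\emph{Step 4.} Lemma~\ref{le:barrier} applies with $H=\eta-f$, $s_0=\delta-\beta/2$ and $s_1=\delta$. It gives $\psi\leq s_0$ on $B^+$. On the other hand, take a Lebesgue point $x$ of $u$ with $\zeta(x)>s_0$, and a point $y\in B^+$ nearest to $x$. Then $\psi(y)\geq u(x)-g(x)=\zeta(x)>s_0$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:main}]
The negative part of $\sd_A$ is bounded and has bounded support. A minimizer $B$ thus exists by (F1) and Fatou's lemma. It satisfies \eqref{inward} with $f=\sd_A/h$, and $X\setminus B$ satisfies \eqref{inward} with $f=-\sd_A/h=\sd_{X\setminus A}/h$. We shall only use \eqref{inward}, so it suffices to treat the upper sign.

Since $\sd_A$ is $1$-Lipschitz, $G=(d_B^+-\sd_A)/h-Kd_B^+$ satisfies \eqref{foot}. Proposition~\ref{pr:distance} gives \eqref{regular}.

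For \eqref{displacement}, put $C=16C_0$. Fix $x_0$, and let $r=d(\cdot,x_0)$ and $R=\min(d_A^+(x_0),1)$. We may assume that $R^2>Ch$. Then $R':=R-8C_0h/R>R/2$ and $f\geq(R-r)/h$. Choose a smooth nondecreasing function $\omega$ on $[0,\infty)$, constant near $0$, with $\omega(s)\geq\max(s,R/8)$ and with $\omega(s)=s$ for $s\geq R/4$. Let $\Psi'(s^2/2)=1/\omega(s)$ and $\psi=-\Psi(r^2/2)$. Then $\Psi$ is concave, $\psi$ is $1$-Lipschitz, and $\lip\psi=1$ on $\{r>R/4\}$. By Lemma~\ref{le:calculus}(c) and (d),
\[
 \Delta\psi\geq H:=-8C_0/R\qquad\text{in }U=B_2(x_0).
\]
Moreover, $H+f>0$ on $\{r<R'\}$. We apply Lemma~\ref{le:barrier}, with the levels $s_0$ and $s_1$ that correspond to $r=R'$ and $r=R/4$. It gives $d_B^+(x_0)\geq R'$, and $R'^2\geq R^2-Ch$.
\end{proof}

\section{Level set mean curvature flow}\label{sec:flow}

\subsection{The notion of solution}
If $E\subset X\times[0,\infty)$ is closed, then $d_E$ is lower semicontinuous with values in $[0,\infty]$. We interpret \eqref{formal} in the viscosity sense in time and in the variational sense in space.

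\begin{definition}\label{de:flow}
A closed set $E\subset X\times[0,\infty)$ is a \emph{superflow} if it has the following two properties.
\begin{enumerate}
\item[(i)] If $(x,t)\in E$ and $t>0$, then $d_E(x,s)\to0$ as $s\nearrow t$.
\item[(ii)] Let $I\subset(0,\infty)$ be a compact interval, $\theta\in C^1(I)$, $a\in\R$, and let $U\subset X$ be open and nonempty. Put
\begin{equation}\label{reduced}
 f(x)=\min_{t\in I}\big(d_E(x,t)-\theta(t)\big).
\end{equation}
Suppose that for every $x\in U$ and every minimizer $t$ in \eqref{reduced},
\begin{equation}\label{test}
 t\in\operatorname{int}I,\qquad0<d_E(x,t)<\infty,\qquad\theta'(t)-Kd_E(x,t)<a .
\end{equation}
Then $\Delta f\leq a$ in $U$.
\end{enumerate}
\end{definition}

Under \eqref{test}, the function $f$ is finite and $1$-Lipschitz. A superflow restarted at a later time is again a superflow. A superflow for $K$ is also a superflow for every $K'<K$.

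\begin{example}\label{ex:smooth}
Let $X$ be a complete Riemannian manifold with $\mathrm{Ric}\geq K$. Let $(E_t)_{0\leq t\leq T}$ be a smooth mean curvature flow of closed hypersurfaces, and put $E_t=\emptyset$ for $t>T$. Then $E$ is a bounded superflow.

Property (i) is clear. For (ii), let $t$ be a minimizer for $x\in U$, and let $y\in E_t$ be nearest to $x$. Let $\nu$ be the initial direction of a geodesic from $y$ to $x$, and $\vec H$ the mean curvature vector at $y$. By the first variation of length,
\[
 \theta(s)-\theta(t)\leq d_E(x,s)-d_E(x,t)\leq-(s-t)\,\vec H\cdot\nu+o(t-s)\qquad\text{as }s\nearrow t.
\]
Hence $\theta'(t)\geq-\vec H\cdot\nu$. The Riccati inequality along the geodesic gives $\Delta d_E(\cdot,t)\leq-\vec H\cdot\nu-Kd_E(x,t)<a$ at $x$ in the barrier sense. Since $d_E(\cdot,t)-\theta(t)$ touches $f$ from above at $x$, we have $\Delta f\leq a$ in $U$ in the barrier sense. This implies the distributional inequality, which is \eqref{lap}.
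\end{example}

\subsection{Comparison principle}
We now prove Theorem~\ref{th:comparison}. Only the time variable has to be doubled, because the two distance functions can be compared at the midpoints between the sets.

\subsubsection{Choice of the times}
Let $E$ be bounded. Then $(t,s)\mapsto\dist(E_t,F_s)$ is lower semicontinuous, and the distance is attained when it is finite. Put $\delta(t)=\dist(E_t,F_t)$. By (i), $\limsup_{s\nearrow t}\delta(s)\leq\delta(t)$ for $t>0$.

If the assertion fails, there are $0<r<\delta(0)$ and a first time $T>0$ with $e^{-KT}\delta(T)\leq r$. Then $e^{-Kt}\delta(t)>r$ on $[0,T)$, and $e^{-Kt}\delta(t)\to r$ as $t\nearrow T$. For small $\eta>0$ we therefore have
\[
 \mu:=\min_{0\leq t<T}\Big(e^{-Kt}\delta(t)+\frac\eta{T-t}\Big)<\delta(0).
\]
Let $\vartheta(t)=e^{Kt}(\mu-\eta/(T-t))$. Then $\vartheta'<K\vartheta$ and $\vartheta\leq\delta$ on $[0,T)$, and $\{\vartheta=\delta\}$ is a nonempty compact subset of $(0,T)$. Choose a compact interval $I\subset(0,T)$ that contains this set in its interior. For $\e>0$, let $(\hat t,\hat s)$ minimize
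\[
 \dist(E_t,F_s)-\vartheta(t)+\frac{(t-s)^2}{2\e}
\]
over $I\times I$, and put $\hat\delta=\dist(E_{\hat t},F_{\hat s})$. The minimum is at most zero. By lower semicontinuity, along a sequence $\e\to0$ both times converge to some $t_*$ with $\vartheta(t_*)=\delta(t_*)>0$, and $\hat\delta\to\vartheta(t_*)$. We can thus fix $\e$ such that
\begin{equation}\label{strict}
 \hat t,\hat s\in\operatorname{int}I,\qquad0<\hat\delta<\infty,\qquad\vartheta'(\hat t)<K\hat\delta .
\end{equation}

\subsubsection{Comparison at the midpoints}
Put $p=(\hat t-\hat s)/\e$ and
\begin{align*}
 \theta_E(t)&=\vartheta(t)-\vartheta(\hat t)-p(t-\hat t)-(1+\e^{-1})(t-\hat t)^2,\\
 \theta_F(s)&=p(s-\hat s)-(1+\e^{-1})(s-\hat s)^2 .
\end{align*}
Minimality of $(\hat t,\hat s)$ and the triangle inequality give, for $x\in X$ and $t,s\in I$,
\begin{equation}\label{decoupled}
 d_E(x,t)-\theta_E(t)+d_F(x,s)-\theta_F(s)\geq\hat\delta+(t-\hat t)^2+(s-\hat s)^2 .
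\end{equation}
Define $f_E$ and $f_F$ by \eqref{reduced}. Then $f_E+f_F\geq\hat\delta$. Let $Z=\{f_E=f_F=\hat\delta/2\}$. This set contains the midpoints of the shortest geodesics from $E_{\hat t}$ to $F_{\hat s}$. By \eqref{decoupled}, for $x\in Z$ the only minimizers in \eqref{reduced} are $\hat t$ and $\hat s$, so $d_E(x,\hat t)=d_F(x,\hat s)=\hat\delta/2$. Thus $Z$ is nonempty and compact.

Let $x_i\to x\in Z$, and let $t_i$ be minimizers for $f_E(x_i)$. Lower semicontinuity of $d_E$ and continuity of $f_E$ imply that $t_i\to\hat t$ and $d_E(x_i,t_i)\to\hat\delta/2$. The same holds for $F$. Given $\beta>0$, property (ii) therefore yields a neighborhood $U$ of $Z$ in which
\[
 \Delta f_E\leq\vartheta'(\hat t)-p-K\hat\delta/2+\beta,\qquad\Delta f_F\leq p-K\hat\delta/2+\beta .
\]
Let $\Psi(z)=z+\beta(z-\hat\delta/2)^2$. By Lemma~\ref{le:calculus}(c), after shrinking $U$,
\[
 \Delta\Psi(f_E)\leq\vartheta'(\hat t)-p-K\hat\delta/2+4\beta\qquad\text{in }U.
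\]
The set of minimum points of $\Psi(f_E)+f_F$ is exactly $Z$. Lemma~\ref{le:calculus}(a) gives $\vartheta'(\hat t)-K\hat\delta+5\beta\geq0$. For small $\beta$ this contradicts \eqref{strict}.

Finally, let $u,v$ be level set solutions with $u\leq v$ at $t=0$, and let $\lambda<\mu$. One of the superflows $\{v\leq\lambda\}$ and $\{u\geq\mu\}$ is bounded, because $\lambda<0$ or $\mu>0$. They start at a positive distance and hence never meet. Thus $u\leq v$, and Theorem~\ref{th:comparison} is proved. \qed

\subsection{Stability and existence of solutions}
The two \emph{tracks} of a discrete flow are the closed sets $\bigcup_jA_j^+\times\{jh\}$ and $\bigcup_jA_j^-\times\{jh\}$. By \eqref{displacement}, a track $E$ satisfies
\begin{equation}\label{speed}
 \min(d_E(x,t),1)^2\geq\min(d_E(x,s),1)^2-C(t-s),\qquad x\in X,\ 0\leq s\leq t,
\end{equation}
when $s$ and $t$ are multiples of $h$. A closed set that satisfies \eqref{speed} at all times has property (i). For such a set, $E_t$ lies within distance $1$ of $E_s$ if $0\leq C(t-s)<1$. Hence it is bounded if $E_0$ is compact, and it is empty if $E_0$ is empty.

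\subsubsection{Limits of superflows}
One statement covers both the discrete flows and the change of the space. Recall that every sequence of closed subsets of $Y\times[0,\infty)$ has a Kuratowski convergent subsequence.

\begin{proposition}\label{pr:closure}
Let $X_n\to X_\infty$ in $Y$. Let $E^n\subset X_n\times[0,\infty)$ be either superflows satisfying \eqref{speed}, or tracks with time steps $h_n\to0$. If $E^n\to E$ in the Kuratowski sense, then $E$ is a superflow in $X_\infty$ satisfying \eqref{speed}. Every point of $E_0$ is a limit of points of $E^n_0$.
\end{proposition}

\begin{proof}
We regard $d_n:=d_{E^n}$ and $d_E$ as functions on $Y\times[0,\infty)$. Let $x_n\to x$. Since $Y$ is proper,
\begin{equation}\label{kuratowski}
 \liminf_{n\to\infty}d_n(x_n,t_n)\geq d_E(x,t)\qquad\text{for all }t_n\to t,
\end{equation}
and $d_n(x_n,t_n)\to d_E(x,t)$ for some $t_n\to t$. Using the second fact at time $t$ and the first at time $s<t$, we obtain \eqref{speed} for $E$, and so (i). If $E^n\ni(x_n,t_n)\to(x,0)$, then $d_n(x_n,0)\to0$ by \eqref{speed}. This is the claim about $E_0$.

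It remains to prove (ii). Let $I,\theta,a,U,f$ be as in (ii), and let $0\leq\rho\in\Lip_c(U)$. Choose a bounded open set $V\subset Y$ with $\supp\rho\subset V$ and $\overline V\cap X_\infty\subset U$. Extend $\rho$ to a nonnegative function in $\Lip_c(V)$. Define $f_n$ by \eqref{reduced} with $d_n$ in place of $d_E$.

\emph{Step 1: $\Delta f_n\leq a$ in $V\cap X_n$ for large $n$.} Let $x_n\in V\cap X_n$ converge to $x$ along a subsequence, so that $x\in U$. The minimizers for $f(x)$ are interior to $I$. Hence the two facts above show that $f_n(x_n)\to f(x)$. They also show that minimizers $t_n$ for $f_n(x_n)$ can accumulate only at minimizers $t$ for $f(x)$, and that $d_n(x_n,t_n)\to d_E(x,t)$ along the corresponding subsequence. By compactness, $\sup_{V\cap X_n}|f_n-f|\to0$, and there is $\beta>0$ such that
\begin{equation}\label{margin}
 \dist(t,\partial I)>\beta,\qquad\beta<d_n(x,t)<\infty,\qquad\theta'(t)-Kd_n(x,t)<a-\beta
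\end{equation}
for all large $n$, all $x\in V\cap X_n$ and all minimizers $t$ for $f_n(x)$. If $E^n$ is a superflow, the claim follows from (ii).

Now let $E^n$ be a track, say with the upper sign, and write $h=h_n$. Then $f_n$ is the minimum of finitely many functions $d^+_{A_j}-\theta(jh)$, where we discard the infinite ones. Suppose that $t=jh$ is a minimizer at $x\in V\cap X_n$. By \eqref{margin}, both $A_j^\pm$ are nonempty, and hence so are $A_{j-1}^\pm$. For large $n$ we also have $t-h\in I$, so
\[
 d^+_{A_{j-1}}(x)\geq d^+_{A_j}(x)-\big(\theta(t)-\theta(t-h)\big)>0 .
\]
Thus $\sd_{A_{j-1}}(x)=d^+_{A_{j-1}}(x)$. The right-hand side of \eqref{regular} at $x$ is then at most
\[
 \frac{\theta(t)-\theta(t-h)}h-Kd_n(x,t),
\]
which is less than $a$ for large $n$, uniformly in $x$. By Theorem~\ref{th:main}, we have $\Delta d^+_{A_j}\leq a$ in the open subset of $X_n\setminus A_j^+$ where that right-hand side is less than $a$. Lemma~\ref{le:calculus}(b) proves the claim.

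\emph{Step 2: passage to the limit.} Fix $\e>0$ and $w\in\Lip_c(Y)$ with $w=f+\rho-3\e$ on $V$. Take $w_n$ from (F5) with $\Ch_n(w_n)\to\Ch_\infty(w)$. Truncating $w_n$ between $w-\e$ and $w+\e$ increases its energy by at most $\frac12(\Lip w)^2m_n(\{|w_n-w|>\e\})$, which tends to zero. So we may assume that $|w_n-w|\leq\e$.

For large $n$ we have $w_n-f_n\leq\rho-\e$ on $V\cap X_n$. Hence $\rho_n:=(w_n-f_n)_+1_V$ belongs to $\Lip_c(V\cap X_n)$, and $\|\rho_n-(\rho-3\e)_+\|_{L^2(m_n)}\to0$. By Step 1,
\[
 \Ch_n(w_n-\rho_n)-\Ch_n(w_n)=\frac12\int\big(\lip^2f_n-\lip^2(f_n+\rho_n)\big)\,dm_n\leq a\int\rho_n\,dm_n .
\]
Applying the lower bound in (F5) to $w_n-\rho_n$, we obtain on $X_\infty$
\[
 \frac12\int_{\{\rho>3\e\}}\big(\lip^2f-\lip^2(f+\rho)\big)\,dm_\infty\leq a\int(\rho-3\e)_+\,dm_\infty .
\]
Letting $\e\to0$ gives \eqref{lap}.
\end{proof}

\subsubsection{Existence}

\begin{proof}[Proof of Theorem~\ref{th:wellposed}]
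For $\lambda<0$ consider discrete flows from the bounded set $\{u^0<\lambda\}$, and for $\lambda>0$ from $\{u^0>\lambda\}$. Pass to the limit in both tracks along a sequence $h\to0$, which may depend on $\lambda$. Proposition~\ref{pr:closure}, with $X_n=X$, gives superflows $E^\lambda$ and $F^\lambda$ that satisfy \eqref{speed} and
\[
 E^\lambda\cup F^\lambda=X\times[0,\infty),\qquad E_0^\lambda\subset\{u^0\leq\lambda\},\qquad F_0^\lambda\subset\{u^0\geq\lambda\}.
\]
If $\lambda<\mu$, one of $E^\lambda$ and $F^\mu$ is bounded, so $E^\lambda\cap F^\mu=\emptyset$ by Theorem~\ref{th:comparison}. Consequently $E^\lambda\subset E^\mu$ and $F^\mu\subset F^\lambda$. Also, $E^{-\lambda}=F^\lambda=\emptyset$ for $\lambda>\max|u^0|$. The function $u(x,t):=\inf\{\lambda\neq0:(x,t)\in E^\lambda\}$ is therefore finite, and for every $\nu\in\R$
\[
 \{u\leq\nu\}=\bigcap_{\lambda>\nu,\ \lambda\ne0}E^\lambda,\qquad\{u\geq\nu\}=\bigcap_{\lambda<\nu,\ \lambda\ne0}F^\lambda .
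\]
These sets are closed, so $u$ is continuous. The same identities at $t=0$ give $u(\cdot,0)=u^0$. Monotone intersections are Kuratowski limits. By Proposition~\ref{pr:closure}, the sets above are superflows and satisfy \eqref{speed}. The sets $E^\lambda$ with $\lambda<0$ and $F^\lambda$ with $\lambda>0$ all start in $\supp u^0$. By \eqref{speed} they stay in one compact set up to any given time. Thus $u$ is a level set solution.

Uniqueness follows from Theorem~\ref{th:comparison}. It implies independence of $K$, since a solution for $K$ is a solution for every smaller constant. The definition does not involve $N$. If $u(x,t)=\lambda<\mu=u(y,t)$, then Theorem~\ref{th:comparison} applied to $\{u\leq\lambda\}$ and $\{u\geq\mu\}$ gives $d(x,y)\geq e^{Kt}(\mu-\lambda)/\Lip u^0$. Lastly, let $\{u^0\leq\lambda\}$ be compact. Then $\{u\leq\lambda\}$ is bounded by \eqref{speed}. Any bounded superflow starting in $\{u^0\leq\lambda\}$ avoids $\{u\geq\mu\}$ for all $\mu>\lambda$, and so lies in $\{u\leq\lambda\}$.
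\end{proof}

\subsubsection{Stability and consistency}

\begin{proof}[Proof of Theorem~\ref{th:stability}]
By uniqueness, each $u_n$ is the solution constructed above, so its sublevel sets satisfy \eqref{speed}. Suppose that $u_n(x_n,t_n)\leq\lambda<\mu\leq u_\infty(x,t)$ along a subsequence. Let $E$ be a Kuratowski limit of $\{u_n\leq\lambda\}$ along a further subsequence. By Proposition~\ref{pr:closure}, it is a superflow satisfying \eqref{speed}, with $E_0\subset\{u^0\leq\lambda\}$. The superflows $E$ and $\{u_\infty\geq\mu\}$ are initially disjoint, and one of them is bounded. Both contain $(x,t)$, which contradicts Theorem~\ref{th:comparison}. The opposite inequality follows by considering $-u_n$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:consistency}]
(a) Let $E^+$ and $E^-$ be limits of the two tracks along a subsequence. By Proposition~\ref{pr:closure}, $E^+$ is a bounded superflow starting in $\{u^0\leq\lambda\}$. It avoids $\{u\geq\mu\}$ for every $\mu>\lambda$. The superflow $E^-$ starts in $\{u^0\geq\lambda\}$. For $\mu<\lambda$, the superflow $\{u\leq\mu\}$ starts in $A_0$, so it is bounded and avoids $E^-$. Hence $E^+\subset\{u\leq\lambda\}$ and $E^-\subset\{u\geq\lambda\}$.

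(b) The set $A$ minimizes the integral term in \eqref{atw}. Hence the perimeter does not increase along a discrete flow. Fix $t$, and let $\lambda<0$ satisfy $m(\{u(\cdot,t)=\lambda\})=0$. By (a), the discrete flows from $\{u^0<\lambda\}$, taken at step $\lfloor t/h_n\rfloor$, converge in $L^1_{\rm loc}$ to $\{u(\cdot,t)<\lambda\}$. Thus $P(\{u(\cdot,t)<\lambda\})\leq P(\{u^0<\lambda\})$. Positive levels are handled by considering $-u$. The coarea formula gives $\TV(u(\cdot,t))\leq\TV(u^0)$, and we can restart the solution at any time.

(c) A \emph{weak set flow} is a closed subset of space-time that stays disjoint from any smooth mean curvature flow of closed hypersurfaces from which it is disjoint at the initial time of the latter. The classical level set flow $\mathcal F$ of a closed set is the largest weak set flow starting from it. On a complete manifold with a lower Ricci bound, if the initial set is compact, then $\mathcal F$ is compact on bounded time intervals and avoids every weak set flow that is initially disjoint from it \cite{HW}.

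By Example~\ref{ex:smooth} and Theorem~\ref{th:comparison}, every superflow is a weak set flow. Let $\mathcal F$ start from $\{u^0\leq\lambda\}$. Then $\{u\leq\lambda\}\subset\mathcal F$ by maximality. Conversely, $\mathcal F$ avoids $\{u\geq\mu\}$ for all $\mu>\lambda$. Hence $\mathcal F=\{u\leq\lambda\}$.
\end{proof}

\begin{example}
The common lower Ricci bound in Theorem~\ref{th:stability} cannot be dropped. On $\R^2$ consider the metrics $e^{2\phi_n}|dx|^2$, where $\phi_n=n^{-1}\chi(|x|)\sin(n^2|x|)$ and $\chi\in C_c^\infty(0,\infty)$ equals $1$ on $[1,2]$. They converge uniformly to the Euclidean metric. For large $n$, the length $2\pi re^{\phi_n(r)}$ has a critical point in $(1,2)$, and the corresponding circle is a closed geodesic. The level set flow of the closed disk of radius $2$ contains this circle forever. In the limit metric it is empty after time $2$.
\end{example}

\end{document}
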